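# Quantitative homogenization of the Plateau problem of higher codimension in a random medium and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider unoriented $k$-dimensional minimal surfaces of codimension at least two in a rotation-invariant Poissonian metric of arbitrary contrast. We prove an algebraic convergence rate for the least area. From it we deduce that the roughness exponent is at most $(4-k)/4$ for $k\le4$, and that height differences are bounded in mean square for $k\ge5$. For $k\ge5$, we also construct complete plane-like minimizers.

## 1. Introduction

Let $k\ge2$, $n\ge2$ and $d=k+n$, and write points of $\mathbb R^d$ as $X=(x,z)\in\mathbb R^k\times\mathbb R^n$. Given a random coefficient $a:\mathbb R^d\to[1,\Lambda]$ and a $(k-1)$-dimensional cycle $\Gamma$, consider the Plateau problem
$$m(\Gamma)=\min\{\mathcal E(A):\partial A=\Gamma\},\qquad \mathcal E(A)=\int_Aa\,d\mathcal H^k. \tag{1.1}$$
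Here $\mathcal E$ is the $k$-area in the Riemannian metric $a^{2/k}|dX|^2$. On large scales it should behave like a multiple $\nu$ of the Euclidean area.

We ask how fast the least area approaches this limit, and how far a minimizer with flat boundary wanders. The physics literature predicts that such surfaces stay flat when $k\ge5$, whatever the codimension (see [F, DEHP]). We prove this prediction, and an algebraic rate, for a Poissonian medium with no smallness assumption on the disorder.

### 1.1. Relevant literature

For curves in a periodic medium, the cost function stays within bounded distance of its homogenized limit. The proof cuts a minimizer into pieces, moves them by symmetries of the medium, and joins them by cheap connectors. This gives superadditivity, which is then iterated over dyadic scales. The argument is due to Burago [B]. It was developed for Hamilton–Jacobi equations by Tran and Yu [TY], and on perforated domains by Han, Jing, Mitake and Tran [HJMT], whose scheme we follow. For curves in random media, see [A] and, in the rotation-invariant case, [BSS, AB].

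For hypersurfaces, plane-like minimizers exist in periodic media [CL]. On random lattices with $d\ge4$, they were constructed in coordinate directions for sufficiently concentrated weights in [BGP]. Bach and Ruf [BR] estimated the fluctuations of the least area of interfaces, and raised the problems of estimating its mean and its minimizers.

In higher codimension, minimizers have no comparison principle, and (1.1) has no max-flow dual. The closest work is by Dembin, Elboim, Hadas and Peled [DEHP]. They proved bounds of the same order as in Theorem 1.2 for a harmonic model, in which the surface is a graph and the area is replaced by the Dirichlet energy. Their proof uses an exact identity for quadratic energies. We know of no earlier rate or height bound for (1.1) with $k,n\ge2$.

### 1.2. Settings

We assume the following throughout.

- **(A1)** $\Pi$ is a Poisson process of constant intensity on $\mathbb R^d$.
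- **(A2)** $a(X)=g(\operatorname{dist}(X,\Pi)^2)$, where $g\in C^2([0,\infty);[1,\Lambda])$ is nondecreasing and is constant on $[1,\infty)$.

Surfaces are unoriented. A *chain* is a compactly supported flat chain modulo $2$ of finite mass $\mathbf M$. Equivalently, it is a bounded rectifiable set of finite measure, and addition is symmetric difference. Put
$$\operatorname{Fill}(\Gamma)=\min\{\mathbf M(A):\partial A=\Gamma\},\qquad \overline m(\Gamma)=\mathbb E\,m(\Gamma).$$
Then $\operatorname{Fill}\le m\le\Lambda\operatorname{Fill}$ and $m(\Gamma+\Gamma')\le m(\Gamma)+m(\Gamma')$. The deterministic function $\overline m$ is invariant under isometries.

A chain $A$ is *minimizing* if $\mathcal E(A)=m(\partial A)$. In that case every restriction $A\cap U$ is minimizing as well.

### 1.3. Main results

Let $Q_R=[0,R]^k\times\{0\}$ and $\nu_R=R^{-k}\overline m(\partial Q_R)$.

**Theorem 1.1.** *Assume (A1)–(A2). There are $\nu\in[1,\Lambda]$ and $C>0$ such that, for $R\ge2$,*
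$$0\le\nu_R-\nu\le CR^{-1/4}\log R.$$

Translated pieces of a surface do not fit together, so the cutting lemma of [B, HJMT] is not available. Mirror images do fit, and we use them instead. Reflections were used for patching by Kesten [K] and Alexander [A].

Next, let $D_L\subset\mathbb R^k\times\{0\}$ be the disc of radius $L$, and let $A_L$ be any measurably chosen minimizing chain with boundary $\partial D_L$. Set
$$\Delta_L(x,y)=\sup\{|z-z'|:(x,z),(x+y,z')\in\operatorname{spt}A_L\},$$
$$\mathsf w(r)=\begin{cases}(1+r)^{(4-k)/4},&k=2,3,\\ \log(2+r),&k=4,\\ 1,&k\ge5.\end{cases}$$

**Theorem 1.2.** *Assume (A1)–(A2). There is $C>0$ such that, for every $y\in\mathbb R^k$,*
$$\limsup_{L\to\infty}\frac1{|D_{L/4}|}\int_{D_{L/4}}\mathbb E\,\Delta_L(x,y)^2\,dx\le C\,\mathsf w(|y|)^2.$$

A *complete minimizer* is a nonzero cycle of locally finite mass whose bounded restrictions are all minimizing.

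**Theorem 1.3.** *Assume (A1)–(A2) and $k\ge5$. On an extension of the probability space there is a complete minimizer $A$ with the following properties. The law of $(\Pi,A)$ is invariant under translations in $x$, the support of $A$ meets every fibre $\{x\}\times\mathbb R^n$, and*
$$\mathbb E\sup\{|z|^2:(x,z)\in\operatorname{spt}A,\ |x|<1\}<\infty.$$

By rotation invariance, any given $k$-plane may replace $\mathbb R^k\times\{0\}$. We do not claim that the exponents in Theorems 1.1 and 1.2 are optimal, and we prove no lower bound on the heights.

The theorems are linked as follows. Bending the medium together with the surface shows that the height approximately solves a linear equation, whose coefficient is a stress tensor. Theorem 1.1 shows that the local averages of this tensor approach $\nu I$ at a rate that is summable over dyadic scales.

**Notations.** We write $B_R(X)$ for balls in $\mathbb R^d$, $D_R(x)$ for balls in $\mathbb R^k$, and $\pi(x,z)=x$. The vector $e_j$ points in the direction of $z_j$. Constants $c,C$ depend on $d$, $g$ and the intensity. We fix $\kappa=1/9$. In Sections 5–7, the scales $R,\rho,\lambda$ are powers of two.

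**Organization of this paper.** Section 2 contains preliminaries. Subadditivity and superadditivity are proved in Section 3, and Theorem 1.1 in Section 4. Section 5 treats the stress tensor, and Section 6 large-scale flatness. Theorems 1.2 and 1.3 are proved in Section 7. Two auxiliary lemmas are proved in Appendix A.

## 2. Preliminaries and concentration of the cost function

Let $\mathbf F(A)=\inf\{\mathbf M(B)+\mathbf M(W):A=B+\partial W\}$ be the flat norm, so that $\operatorname{Fill}(\partial A)\le\mathbf F(A)$. We use the following facts from [Fl] and [Fe, 4.2.26].

- *Compactness.* Chains in a fixed ball with bounded $\mathbf M(A)+\mathbf M(\partial A)$ form an $\mathbf F$-compact set, and $\mathcal E$ is lower semicontinuous. If $A_i\to A$ with bounded masses, then along a subsequence $A_i\cap B_t\to A\cap B_t$ for a.e. $t$.
- *Approximation.* Every chain is a flat limit of polyhedral chains in a fixed ball, with convergence of masses.
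- *Slicing.* If $f$ is $1$-Lipschitz, the slices $\Gamma_t=\partial(A\cap\{f<t\})+(\partial A)\cap\{f<t\}$ satisfy $\int\mathbf M(\Gamma_t)\,dt\le\mathbf M(A)$.
- *Deformation.* For $h>0$, every cycle $\Gamma$ has an approximating cycle $\Gamma'$ made of faces of the grid $h\mathbb Z^d$. It lies within $Ch$ of $\operatorname{spt}\Gamma$, and satisfies $\mathbf M(\Gamma')\le C\mathbf M(\Gamma)$ and $\operatorname{Fill}(\Gamma+\Gamma')\le Ch\mathbf M(\Gamma)$.
- *Filling.* We have $\operatorname{Fill}(\Gamma)\le C\mathbf M(\Gamma)^{k/(k-1)}$ and $\operatorname{Fill}(\Gamma+\pi_\#\Gamma)\le\mathbf M(\Gamma)\sup_{\operatorname{spt}\Gamma}|z|$.
- *Constancy.* A $k$-chain in $\mathbb R^k$ without boundary in a connected open set $D$ equals $0$ or $D$ there.

**Lemma 2.1.** *Minimizers in (1.1) exist. Let $A$ be minimizing.*

1. *If $\mathbf M(\partial A\cap B_{2r}(X))\le C_0r^{k-1}$, then $\mathbf M(A\cap B_r(X))\le C(C_0)r^k$.*
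2. *If $X\in\operatorname{spt}A$ and $A$ has no boundary in $B_r(X)$, then $\mathbf M(A\cap B_r(X))\ge cr^k$.*

*In particular, $\operatorname{spt}A$ lies within $C\operatorname{Fill}(\partial A)^{1/k}$ of $\operatorname{spt}\partial A$.*

The proof is in Appendix A. Call a family of events indexed by $R$ *overwhelming* if, for large $R$, the event depends only on $\Pi\cap B_{R^{3d}}$, and it fails with probability $O(R^{-q})$ for every $q$.

**Proposition 2.2.** *There is an overwhelming family $\mathcal G(R)$ on which every $(k-1)$-cycle $\Gamma$ in $B_{R^2}$ satisfies*
$$|m(\Gamma)-\overline m(\Gamma)|\le C\log R\,\Big(\mathbf M(\Gamma)+\sqrt{\mathbf M(\Gamma)\operatorname{Fill}(\Gamma)}\Big). \tag{2.1}$$

*Proof.* We use the following consequence of Talagrand's convex distance inequality [T]. Let $Z$ be a function of independent variables $\omega_i$. Suppose that, for all $\omega,\omega'$,
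$$Z(\omega')\le Z(\omega)+\sum_{\omega_i'\ne\omega_i}c_i(\omega),\qquad c_i\ge0,\qquad \sum_ic_i(\omega)^2\le v.$$
Then $\mathbb P(|Z-\mathbb EZ|\ge t)\le Ce^{-ct^2/v}$.

Let $\Gamma$ consist of $N\ge1$ faces of the unit grid. Take $Z=m(\Gamma)$, and let the $\omega_i$ be the restrictions of $\Pi$ to unit cubes. For $c_i$ we may take $\Lambda$ times the mass of a minimizer within distance $1$ of the $i$-th cube. Lemma 2.1 gives $c_i\le C$, so we can take $v=C\operatorname{Fill}(\Gamma)$.

Let $\mathcal G(R)$ be the event that $|m-\overline m|(\Gamma)\le\log R\,\sqrt{N\operatorname{Fill}(\Gamma)}$ for all such cycles in $B_{2R^2}$. It fails with probability at most $\sum_{N\ge1}(CR^{2d})^Ne^{-cN\log^2R}$. Since $\operatorname{Fill}(\Gamma)\le CR^{2d}$, it depends only on $\Pi\cap B_{CR^d}$. Finally, deforming a general cycle to the unit grid changes both $m$ and $\overline m$ by at most $C\mathbf M(\Gamma)$. ∎

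## 3. Superadditivity and subadditivity of the averaged cost function

**Lemma 3.1.** *For $R'\ge R$, we have $\nu_{R'}\le\nu_R+CR/R'$. Hence $\nu_R\to\nu:=\inf_R\nu_R\in[1,\Lambda]$.*

*Proof.* Pack $Q_{R'}$ with translates of $Q_R$, and use the flat surface on the remainder. ∎

The next lemma turns any piece of a surface into a competitor with flat boundary.

**Lemma 3.2.** *Let $Q\subset\mathbb R^k$ be a cube of side $r$, and let $\Gamma$ be a cycle in $\partial Q\times\mathbb R^n$ with $\pi_\#\Gamma=\partial Q$. For every integer $N\ge1$,*
$$\nu_{Nr}\,r^k\le\overline m(\Gamma)+CN^{-1}\operatorname{diam}(\operatorname{spt}\Gamma)\,\mathbf M(\Gamma).$$
*In particular, $\overline m(\Gamma)\ge\nu r^k$.*

*Proof.* Translate so that $Q=Q_r$ and $\operatorname{spt}\Gamma$ meets $\{z=0\}$. Reflect $\Gamma$ repeatedly in the walls $\{x_i\in r\mathbb Z\}$, obtaining one copy over each of the $N^k$ cubes that tile $Q_{Nr}$. Let $\Gamma_N$ be the sum of the copies.

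A point over the interior of $Q_{Nr}$ that lies on exactly $l\ge1$ walls belongs to $2^l$ columns. Their copies agree on the intersection of these walls, so they cancel modulo $2$. Thus $\Gamma_N$ lies in $\partial Q_{Nr}\times\mathbb R^n$, has mass at most $CN^{k-1}\mathbf M(\Gamma)$, and projects to $\partial Q_{Nr}$. Connecting it to its projection gives
$$\overline m(\partial Q_{Nr})\le N^k\overline m(\Gamma)+CN^{k-1}\operatorname{diam}(\operatorname{spt}\Gamma)\mathbf M(\Gamma).$$
Divide by $N^k$. The last assertion follows by letting $N\to\infty$. ∎

**Lemma 3.3.** *For $R\ge2$, we have $\nu_R\le\nu_{2R}+CR^{-1/4}\log R$.*

*Proof.* We may take $R$ large. Work on $\mathcal G(R)$, and let $A$ be minimizing with boundary $\partial Q_{2R}$. Then $A$ lies in $B_{CR}$, has mass at most $CR^k$, and projects to $Q_{2R}$.

Put $N=\lceil\sqrt R\rceil$ and $r=R/N$. By slicing, there is a grid of mesh $r$ in $\mathbb R^k$ whose walls carry no mass of $A$, such that
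$$\sum_Q\mathbf M\big(\partial(A\cap\pi^{-1}Q)\big)\le CR^k/r. \tag{3.1}$$
The sum runs over the grid cubes $Q$ in the interior of $Q_{2R}$.

Divide each column $\pi^{-1}Q$ into closed $d$-cubes of side $r$. By Lemma 2.1(2), at most $CN^k$ of them meet $\operatorname{spt}A$; those near $\partial Q_{2R}$ number only $CN^{k-1}$. Discard the columns that contain more than $\sqrt N$ such cubes. At least $(2N)^k(1-CN^{-1/2})$ columns remain.

In a remaining column, the occupied cubes form connected components of diameter at most $C\sqrt Nr$. The part of $A$ in each component has its boundary in $\partial Q\times\mathbb R^n$, so it projects to $0$ or $Q$. These projections add up to $Q$. Hence one part, say $A_Q$, projects to $Q$.

Let $\Gamma_Q=\partial A_Q$. Lemma 3.2 and (2.1) give
$$\nu_Rr^k\le\mathcal E(A_Q)+C\log R\Big(\mathbf M(\Gamma_Q)+\sqrt{\mathbf M(\Gamma_Q)\mathbf M(A_Q)}\Big)+CN^{-1/2}r\,\mathbf M(\Gamma_Q).$$
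Sum over the remaining columns, using (3.1) and the Cauchy–Schwarz inequality. We obtain
$$\nu_R(2R)^k\le m(\partial Q_{2R})+CR^{k-1/4}\log R\qquad\text{on }\mathcal G(R).$$
Taking expectations completes the proof. ∎

## 4. Proof of Theorem 1.1

*Proof of Theorem 1.1.* Lemma 3.1 gives $\nu_R\ge\nu$. Apply Lemma 3.3 at the scales $2^iR$, $i\ge0$, and sum. ∎

We record two consequences for later use.

**Corollary 4.1.** *Fix $C_0$, let $R$ be large, and assume $\mathcal G(R)$. Let $D\subset B_{C_0R}$ be a convex subset of any $k$-plane, and let $\pi$ be the projection onto that plane. Then*
$$\big|m(\partial D)-\nu|D|\big|\le CR^{k-\kappa}. \tag{4.1}$$
*Suppose further that $A\subset B_{C_0R}$ satisfies $\mathbf M(A)\le C_0R^k$, $\pi_\#A=D$ and $\pi(\operatorname{spt}\partial A)\subset\partial D$. If $0\le f\le1$ and $\operatorname{Lip}f\le C_0/R$, then*
$$\int_A(f\circ\pi)\,a\ge\nu\int_Df-CR^{k-\kappa}. \tag{4.2}$$
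*Here $C$ may depend on $C_0$.*

*Proof.* Take a grid of mesh $r=\sqrt R$ satisfying (3.1). The cubes inside $D$ cover all of $D$ except for measure $CrR^{k-1}$. Apply (2.1) and Lemma 3.2 to each $\partial(A\cap\pi^{-1}Q)$, multiply by $\min_Qf$, and sum as above. This gives (4.2).

Applied to a minimizer, (4.2) gives the lower bound in (4.1). For the upper bound, Theorem 1.1 and (2.1) give $m(\partial Q)\le r^k(\nu+Cr^{-1/4}\log R)$ for each cube. Sum over the cubes. ∎

**L
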